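\documentclass[aps,pra]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\RE}{\operatorname{Re}}

\begin{document}

\title{Kink selection and logarithmic delay for the complex Ginzburg-Landau equation modelling fiber lasers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which kink is generated by a localized input pulse under the cubic complex Ginzburg-Landau equation with linear gain, spectral filtering and nonlinear loss. For all values of the dispersion and Kerr coefficients, and for an open dense set of inputs of arbitrary size, the pulse edge is proved to lie at $u_*z-(3/2\lambda)\ln z+O(1)$, with explicit $u_*$ and $\lambda$. The exceptional inputs are exactly the zeros of one complex functional. On an open region of coefficients, and on the whole surface where chirp-free kinks are known, the field near the edge converges in amplitude and phase to a unique kink. This confirms the marginal stability conjecture for those coefficients and inputs. The known tanh kink is shown to be globally stable in a weighted norm, but no localized input generates it.
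\end{abstract}

\maketitle

\section{Introduction}

Light in a fiber laser is shaped by dispersion, Kerr nonlinearity, gain and spectral filtering. The cubic complex Ginzburg-Landau equation (CGLE) is the simplest model containing all four effects \cite{Agr}, and it also describes many other systems far from equilibrium \cite{AK}. With net linear gain the dark state is unstable. A pulse then grows, saturates and broadens, and its edges become fronts, or kinks.

Many traveling waves of the CGLE are known in closed form \cite{SH,CMNW}. Recently Kruglov and Triki \cite{KT} presented kinks and antikinks with one fixed inverse velocity, under one constraint on the coefficients. Their stability discussion concerns net linear loss and does not cover the kinks. It leaves open whether these kinks are stable and which kink an input pulse produces.

The marginal stability conjecture predicts that a localized input spreads at the velocity given by the linearized equation \cite{DL,NB,vS}. Such fronts are called pulled. Formal asymptotics add a logarithmic delay, even when the state behind the front is periodic or chaotic \cite{EvS,Storm}. For real nonnegative solutions of the equation with real coefficients this is Bramson's theorem \cite{Br,HNRR}, whose proofs rely on positivity. For complex solutions with real coefficients, the critical front is stable under small perturbations that preserve its tail \cite{BK,EW,ASGL}, a class which excludes localized inputs. Avery and Scheel proved selection of pulled fronts without positivity, for certain open sets of data \cite{AS,Av}. They need an exponentially stable state behind the front, which phase invariance rules out for the CGLE, and Ref.~\cite{Av} lists the CGLE as a long-standing open problem. To our knowledge, selection of a pattern-forming front has been proved only for pushed fronts, which outrun the linear prediction \cite{ACR,ACRS}.

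In this work we prove the predicted velocity and delay for generic localized inputs of any size, with no restriction on the dispersion or Kerr coefficient. We also prove convergence to a kink for a set of coefficients that contains an open region and all those for which Ref.~\cite{KT} finds kinks with $\beta>0$. No stability of the state behind the front is assumed.

Several ingredients are borrowed. The picture of a front as an absorbing wall for its own diffusive tail comes from Refs.~\cite{EvS,Storm,HNRR}. Our induction over scales is in the spirit of Avellaneda and Lin \cite{AL}. The monotonicity of the cubic term was used by Okazawa and Yokota \cite{OY}, and weighted energies for fronts appear in Refs.~\cite{FM,GR}. The new step is to derive the absorbing wall from $L^2$ dissipation alone.

Section II introduces the model and states the results. Section III locates the front. Section IV proves convergence to the selected kink and stability of the faster kinks, and Sec.~V concludes. Standard estimates are collected in Appendix A.

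\section{Ginzburg-Landau equation and selected kink solutions}

We use the notation of Ref.~\cite{KT}:
\begin{equation}
i\psi_z+(\alpha-i\beta)\psi_{tt}+(\gamma-i\sigma)|\psi|^2\psi-i\delta\psi=0. \label{cgl}
\end{equation}
The envelope $\psi$ depends on distance $z$ and retarded time $t$. Throughout, we assume spectral filtering $\beta>0$, linear gain $\delta>0$ and nonlinear loss $\sigma<0$. The dispersion $\alpha$ and the Kerr coefficient $\gamma$ are arbitrary real numbers. Define
\begin{equation}
u_*=2\sqrt{\frac{\delta(\alpha^2+\beta^2)}{\beta}},\quad
\lambda=\sqrt{\frac{\beta\delta}{\alpha^2+\beta^2}},\quad
\kappa=-\frac{\alpha\delta}{\beta},\quad
\omega_*=-\frac{\alpha\lambda}{\beta},\quad
A=\lambda\sqrt{\frac{\beta}{|\sigma|}},
\end{equation}
and substitute
\begin{equation}
\psi=A\,W(x,s)\,e^{i(\kappa z-\omega_*t)},\qquad x=\lambda(t-u_*z),\qquad s=\beta\lambda^2z .
\end{equation}
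Equation (\ref{cgl}) becomes
\begin{equation}
W_s=p(W_{xx}+2W_x+W)-q|W|^2W,\qquad p=1+\frac{i\alpha}{\beta},\quad q=1+\frac{i\gamma}{\sigma}. \label{W}
\end{equation}
The function $Y=e^xW$ then satisfies
\begin{equation}
Y_s=pY_{xx}-q\,e^{-2x}|Y|^2Y . \label{Y}
\end{equation}
Translations and phase rotations of $W$ give the symmetry
\begin{equation}
Y(x,s)\longmapsto e^{h+i\theta}\,Y(x-h,s). \label{sym}
\end{equation}

We call an input $W_0=e^{-x}Y_0$ localized if it lies in the space $\mathcal X$ with norm
\begin{equation}
\|W_0\|_{\mathcal X}=\|W_0\|_{L^\infty}+\|Y_0\|+\int_0^\infty x|Y_0|\,dx ,
\end{equation}
where $\|\cdot\|$ is the norm of $L^2(\mathbb R)$. This space contains Gaussian pulses and all bounded inputs that vanish for large $t$. The edge of the pulse at level $\eta>0$ is
\[
t_\eta(z)=\sup\{t:\ |\psi(z,t)|\ge\eta A\}.
\]
The opposite edge is treated by the reflection $t\to-t$. We write $y_+=\max(y,0)$.

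\begin{description}\item[1. Position of the front]\end{description}

\noindent\textbf{Theorem 1.} \emph{For all $\alpha$ and $\gamma$ there are a continuous function $m:\mathcal X\to\mathbb C$ and constants $C,\eta_0>0$, depending only on $p$ and $q$, with the following properties.}

\emph{(a) Let $m=m(W_0)\ne0$ and $X(s)=-\frac32\ln s+\ln|m|$. Then}
\begin{gather}
|W(X(s)+y,s)|\le C(1+y_+)e^{-y}\quad\text{for all large $s$, uniformly in $y$}, \label{upper}\\
\limsup_{s\to\infty}\big|e^{y-i\arg m}\,W(X(s)+y,s)-y\big|\le C\quad\text{for each }y\ge0. \label{edge}
\end{gather}
\emph{In particular, for $0<\eta\le\eta_0$,}
\begin{equation}
t_\eta(z)=u_*z-\frac{3}{2\lambda}\ln z+O(1),\qquad z\to\infty. \label{delay}
\end{equation}

\emph{(b) If $m=0$, then $t_\eta(z)-u_*z+\frac{3}{2\lambda}\ln z\to-\infty$ for every $\eta>0$.}

\emph{(c) The inputs with $m\ne0$ are open and dense in $\mathcal X$, and also in its subspace of compactly supported inputs. If $W_0$ has compact support and $\int e^xW_0\,dx\neq0$, then $m(\varepsilon W_0)\ne0$ for all small $\varepsilon>0$. Every complex two-dimensional subspace of $\mathcal X$ contains a nonzero input with $m=0$.}

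Part (b) and the last statement show that the restriction to generic inputs in Eq.~(\ref{delay}) cannot be removed.

\begin{description}\item[2. The selected kink]\end{description}

\noindent\textbf{Theorem 2.} \emph{Suppose that}
\begin{equation}
|\gamma|<\sqrt3\,|\sigma|\qquad\text{or}\qquad \beta\gamma=\alpha\sigma . \label{hyp}
\end{equation}
\emph{Then Eq.~(\ref{W}) has exactly one bounded stationary solution $F$ for which $e^yF(y)-y$ is bounded on $y>0$. Its modulus is strictly decreasing, and as $y\to-\infty$,}
\begin{equation}
\frac{F'}{F}\to ik,\qquad |F|^2\to\frac{|p|}{|q|}(1+k^2),\qquad k=\tan\Big(\frac12\arg\frac qp\Big). \label{wake}
\end{equation}
\emph{For every input with $m\ne0$ and every $L>0$,}
\begin{equation}
\lim_{s\to\infty}\ \sup_{y\ge-L}\big|W(X(s)+y,s)-e^{i\arg m}F(y)\big|=0 . \label{conv}
\end{equation}

The kink therefore joins the dark state to a continuous wave with frequency shift $\omega_*-\lambda k$. The two alternatives in (\ref{hyp}) are $|q|<2$ and $p=q$. The first allows every $\alpha$, including values with $1+\alpha\gamma/(\beta\sigma)<0$, for which all continuous waves are modulationally unstable \cite{AK}. The second is the constraint of Ref.~\cite{KT}. For $p=q$ the profile $F$ is the classical real front of minimal speed, and its existence for $q$ close to $p$ was proved by Goh and Scheel \cite{GS}.

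\begin{description}\item[3. Faster kinks]\end{description}

For $\beta\gamma=\alpha\sigma$, the moving kinks of Ref.~\cite{KT} have the form
\begin{equation}
\psi_K=\Phi(\xi)\,e^{i(\kappa z-\omega t)},\qquad \xi=t-uz,\qquad \omega=-\frac{\alpha u}{2(\alpha^2+\beta^2)}. \label{KT}
\end{equation}
The two types given there are translates of each other, because $2/(1+Se^{2y})=1-\tanh(y+\frac12\ln S)$. Their inverse velocity satisfies
\begin{equation}
|u|=3u_*\sqrt{\frac{\alpha^2+\beta^2}{9\alpha^2+8\beta^2}}>u_* .
\end{equation}
By Theorem 1(a,b), no localized input produces an edge with this velocity. These kinks do attract inputs that share their tail, however large the perturbation.

\medskip
\noindent\textbf{Theorem 3.} \emph{Let $\beta\gamma=\alpha\sigma$, and let (\ref{KT}) be any bounded solution with $|u|>u_*$. Put}
\[
a=\frac{\beta u}{\alpha^2+\beta^2},\qquad \nu=\frac{u^2-u_*^2}{4(\alpha^2+\beta^2)} .
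\]
\emph{If $\psi$ is bounded and $e^{a\xi/2}(\psi-\psi_K)\in H^1$ at $z=0$, then $\|e^{a\xi/2}(\psi-\psi_K)\|_{H^1}=O(e^{-\beta\nu z})$.}

For the kinks of Ref.~\cite{KT}, $\nu=\beta\delta/(9\alpha^2+8\beta^2)$.

\section{Front position for solutions of the Ginzburg-Landau equation}

This section proves parts (a) and (c) of Theorem 1. The only property of the coefficients that we use is $\RE p=\RE q=1$.

\begin{description}\item[1. Half-line representation and dissipation]\end{description}

Let $G(x,s)=(4\pi ps)^{-1/2}e^{-x^2/4ps}$. For $x,x'>0$ put
\begin{equation}
K(x,x',s)=G(x-x',s)-G(x+x',s),\qquad
\Gamma(x,s)=-2G_x=\frac{x\,e^{-x^2/4ps}}{2\sqrt\pi\,(ps)^{3/2}},
\end{equation}
and extend both by zero to $x<0$. A solution of $v_s=pv_{xx}-f$ satisfies, for $x>0$ and $s>s_0$,
\begin{equation}
v=H+\int_{s_0}^s\Big[p\,\Gamma(x,s-s')\,v(0,s')-\int_0^\infty K(x,x',s-s')f(x',s')\,dx'\Big]ds', \label{duh}
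\end{equation}
where $H(x,s)=\int_0^\infty K(x,x',s-s_0)\,v(x',s_0)\,dx'$ solves the problem with an absorbing wall at $x=0$. We measure the departure from that problem by
\begin{equation}
\mu(s)=|v(0,s)|+\|v(\cdot,s)\|_{L^2(x<0)}+\int_0^\infty x|f(x,s)|\,dx .
\end{equation}

For $2\le r\le\infty$ define
\[
\phi_r(x)=e^{-x_+/r},\qquad N_r[v]^2=\int\phi_r|v|^2dx,\qquad \rho_r(s)=\min\big(s^{-3/4},\,r^{3/2}s^{-3/2}\big).
\]
Thus $N_\infty$ is the $L^2$ norm. Equation (\ref{duh}) and the kernel bound (\ref{K1}) give
\begin{equation}
N_r[v-H](s)\le\mu(s)+C\int_{s_0}^s\rho_r(s-s')\,\mu(s')\,ds'. \label{lin}
\end{equation}

Now let $v$ solve Eq.~(\ref{Y}), so that $f=qe^{-2x}|v|^2v$. Multiply the equation by $\phi_r\bar v$, integrate, and use $|\phi_r'|\le\phi_r/r$. This gives
\begin{equation}
\frac{d}{ds}N_r^2+D\le\frac{|p|^2}{r^2}N_r^2,\qquad D=\int\phi_r\big(|v_x|^2+e^{-2x}|v|^4\big)dx. \label{diss}
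\end{equation}
The basic observation is that the dissipation $D$ controls $\mu$, uniformly in $r$:
\begin{equation}
\mu\le C\,\Theta(D),\qquad \Theta(D)=D^{9/20}+D^{3/4}. \label{wall}
\end{equation}

To prove this for $D>0$, put $L=\frac12(\ln D^{-1})_+$. The Cauchy-Schwarz inequality gives
\[
\int_{x<-L}|v|^2dx\le e^{-L}D^{1/2}\le D .
\]
Hence $|v|^2\le D$ at some point of $[-L-1,-L]$. Integrating $v_x$ from that point gives $|v|^2\le2(L+2)D$ on $[-L,0]$. The first two terms of $\mu$ are therefore at most $C(1+L)D^{1/2}\le C\Theta(D)$. For the third term, H\"older's inequality and $r\ge2$ give
\[
\int_0^\infty xe^{-2x}|v|^3dx\le D^{3/4}\Big(\int_0^\infty x^4e^{-x/2}dx\Big)^{1/4}.
\]
This proves (\ref{wall}).

The function $\Theta$ is increasing and concave. Integrating (\ref{diss}) and applying Jensen's inequality, we obtain for $0<\tau\le3r^2$
\begin{equation}
N_r(s+\tau)\le CN_r(s),\qquad
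\int_s^{s+\tau}\mu\,ds'\le C\tau\,\Theta\big(N_r(s)^2/\tau\big). \label{avg}
\end{equation}

\begin{description}\item[2. The functional $m$]\end{description}

In this item the constants may also depend on an upper bound for $\|W_0\|_{\mathcal X}$. Take $v=Y$, $s_0=0$, $r=\infty$, and set $S(T)=1+\int_0^T\mu\,ds$. By (\ref{avg}), $S(1)\le C$. By (\ref{K1}), $\|H(s)\|\le Cs^{-3/4}$.

The norm $\|Y(s)\|$ is nonincreasing by (\ref{diss}). Averaging (\ref{lin}) over $T/2<s<T$ therefore gives
\[
\|Y(T)\|\le CT^{-3/4}S(T),\qquad T\ge1 .
\]
We insert this in (\ref{avg}). Since $\|Y(T)\|^2/T$ is bounded, the power $9/20$ dominates in $\Theta$, and
\[
S(2T)-S(T)\le CT\big(T^{-5/2}S(T)^2\big)^{9/20}\le CT^{-1/8}S(T).
\]
The product of $1+CT^{-1/8}$ over $T=1,2,4,\dots$ converges. Hence $S$ is bounded, and
\begin{equation}
\int_T^\infty\mu\,ds\le CT^{-1/8},\qquad T\ge1. \label{tail}
\end{equation}

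The quantity $J(s)=pY(0,s)-\int_0^\infty xf\,dx$ satisfies $|J|\le C\mu$. We can thus define
\begin{equation}
M=\int_0^\infty xY_0\,dx+\int_0^\infty J\,ds,\qquad m=\frac{M}{2\sqrt\pi\,p^{3/2}} . \label{M}
\end{equation}
This number is the amplitude of the diffusive tail, in the sense that
\begin{equation}
\lim_{T\to\infty}T^{-1/4}\int_T^{2T}\|Y(s)-M\Gamma(s)\|\,ds=0 . \label{dip}
\end{equation}

To see this, fix $T_0$ and let $M_0$ be given by (\ref{M}) with the $s$ integral stopped at $T_0$. By (\ref{K1}), (\ref{K4}) and dominated convergence, $H$ and the part $s'<T_0$ of (\ref{duh}) add up to $M_0\Gamma(s)+o(s^{-3/4})$ in $L^2$. The part $s'>T_0$, the region $x<0$ and the difference $M-M_0$ each contribute at most $C\int_{T_0}^\infty\mu\,ds$ to the expression in (\ref{dip}). Letting $T_0\to\infty$ proves the claim.

Scaling gives
\begin{equation}
\|\Gamma(s)\|=\|\Gamma(1)\|\,s^{-3/4},\qquad \|\Gamma(\cdot-h,s)-\Gamma(\cdot,s)\|\le C|h|s^{-5/4}. \label{shift}
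\end{equation}
So (\ref{dip}) determines $M$, and the symmetry (\ref{sym}) multiplies $m$ by $e^{h+i\theta}$. It is therefore enough to study solutions with $m=1$ or $m=0$.

\begin{description}\item[3. From the diffusive tail to the front]\end{description}

Let $m\in\{0,1\}$. In this item the constants depend only on $p$ and $q$, while $T$ is large depending on the solution. By (\ref{sym}), the function
\begin{equation}
Z(y,\tau)=T^{3/2}\,Y\big(y-\tfrac32\ln T,\,T+\tau\big)=e^y\,W\big(y-\tfrac32\ln T,\,T+\tau\big)
\end{equation}
solves Eq.~(\ref{Y}). By (\ref{dip}) and (\ref{shift}), there is $\tau_0\in[-3T/4,-T/2]$ with
\[
\|Z(\tau_0)-MT^{3/2}\Gamma(T+\tau_0)\|=o(T^{3/4}).
\]
In particular $\|Z(\tau_0)\|\le CT^{3/4}$.

We apply item 1 to $v=Z$, starting at $\tau_0$. The function $\Gamma$ itself solves the absorbing wall problem. By (\ref{K2}), uniformly for $y>0$ and $\tau\ge-T/4$,
\begin{equation}
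H(y,\tau)=m\,y\,(1+\tau/T)^{-3/2}e^{-y^2/4p(T+\tau)}+o(1)\,y . \label{H}
\end{equation}

We now descend from the scale $\sqrt T$ to a scale of order one. Put
\[
r_j=2^{-j}|\tau_0|^{1/2},\qquad n_j=r_j^{-3/2}N_{r_j}[Z](-r_j^2).
\]
The $L^2$ bound on $Z$ gives $n_0,n_1\le C$. Let $j\ge2$ and $r=r_j\ge2$. By (\ref{avg}), $N_r(-r^2)$ is at most $C$ times the mean of $N_r$ over $-4r^2<\tau<-r^2$. We estimate this mean by (\ref{lin}). Equation (\ref{H}) holds on this interval, so $H$ contributes at most $Cr^{3/2}$. The mean of $\rho_r(\tau-\tau')$, taken to be zero for $\tau<\tau'$, is at most
\[
Cr^{3/2}\max(r^2,|\tau'|)^{-3/2}.
\]
Splitting the $\tau'$ integral at the points $-r_l^2$ and using (\ref{avg}) at each scale $r_l$, we find
\begin{equation}
n_j\le C+C\sum_{l<j}r_l^{-3}\int_{-r_l^2}^0\mu\,d\tau'
\le C_1+C_1\sum_{l<j}r_l^{-1}\,\Theta(r_ln_l^2). \label{rec}
\end{equation}

We may assume $n_0,n_1\le C_1$. If $n_l\le2C_1$ for all $l<j$, the last sum is at most $C_2r_j^{-1/4}$, where $C_2$ depends only on $C_1$. By induction, $n_j\le2C_1$ as long as $r_j\ge r_*:=\max(2,C_2^4)$. It follows that
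\begin{equation}
N_r[Z](-1)\le Cr^{3/2}\qquad\text{for all }r\ge r_* . \label{lip}
\end{equation}
For $r\le r_0$ this uses (\ref{avg}) at the scale $r_j\in[r,2r)$, and for $r>r_0$ it uses the $L^2$ bound.

By (\ref{bound}), the smoothing estimate (\ref{smooth}) applies on $-1\le\tau\le0$. Together with the Cauchy-Schwarz inequality and (\ref{lip}) for $r=r_*+y_+$, it gives
\[
|Z(y,0)|\le C(1+y_+)^{3/2}.
\]
This holds for every large $T$. Applying it with $T+\tau$ in place of $T$, we get the same bound for $Z(y,\tau)$ on $\tau_0\le\tau\le T$. On that interval we thus have $|Z|\le C$ for $y\le0$ and $|f|\le Ce^{-y}$ for $y>0$. Equations (\ref{duh}) and (\ref{K3}) now yield
\begin{equation}
|Z(y,\tau)-H(y,\tau)|\le C,\qquad y\in\mathbb R,\quad \tau_0<\tau\le T. \label{main}
\end{equation}

At $\tau=0$ and for $m=1$, Eqs.~(\ref{H}) and (\ref{main}) give (\ref{upper}) and (\ref{edge}). The bound (\ref{upper}) gives the upper estimate in (\ref{delay}). The bound (\ref{edge}) at $y=C+2$ gives the lower estimate, with $\eta_0=e^{-C-2}$. This proves Theorem 1(a). For $m=0$ the same argument gives (\ref{upper}) with $X(s)=-\frac32\ln s$.

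\begin{description}\item[4. Generic and exceptional inputs]\end{description}

Consider a sequence of inputs that is bounded in $\mathcal X$, with $Y_0^n\to Y_0$ in $L^2$ and $W_0\in\mathcal X$. We claim that
\begin{equation}
\int_0^\infty J^n\,ds\to\int_0^\infty J\,ds . \label{cont}
\end{equation}
The solutions $W^n$ and $W$ are uniformly bounded, so (\ref{smooth}) applies to $Y^n$, $Y$ and $Y^n-Y$. Each of these is bounded pointwise by $Ce^{Cs}s^{-1/4}$ times its initial $L^2$ norm. Hence
\[
|J^n-J|\le Ce^{Cs}s^{-3/4}\|Y_0^n-Y_0\| .
\]
Together with the uniform bound (\ref{tail}), this proves (\ref{cont}). In particular $m$ is continuous on $\mathcal X$, and the set $m\ne0$ is open.

For density, suppose that $M=0$ for the input $Y_0$. Choose a smooth $\chi\ge0$ supported in $[1,2]$ with $\int x\chi\,dx=1$, and add $\varepsilon n^{-2}\chi(x/n)$ to $Y_0$. As $n\to\infty$, this perturbation tends to zero in $L^2$ and its size in $\mathcal X$ tends to $\varepsilon$. By (\ref{M}) and (\ref{cont}), the new value of $M$ tends to $\varepsilon\neq0$. The perturbation has compact support, so both density statements follow.

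For a weak input $\varepsilon Y_0$ of compact support, apply (\ref{sym}) with $\theta=0$ and $\varepsilon he^h=1$. The new input is $h^{-1}Y_0(x-h)$. As $\varepsilon\to0$ it stays bounded in $\mathcal X$ and tends to zero in $L^2$, and its first moment tends to $\int Y_0\,dx$. By (\ref{cont}), its value of $M$ tends to $\int Y_0\,dx\ne0$.

Finally, suppose that $m$ has no zero on the unit sphere $S^3$ of a complex two-dimensional subspace. Since $m(e^{i\theta}W_0)=e^{i\theta}m(W_0)$, the continuous map $m/|m|$ sends a circle in $S^3$ to a loop of winding number one. This is impossible, because $S^3$ is simply connected. Theorem 1(c) is proved.

\section{Stability analysis for kink solutions}

Let $\mathcal C_m$ be the set of solutions $Z(y,s)$ of Eq.~(\ref{Y}) on all of $\mathbb R^2$ for which both $e^{-y}Z$ and $Z-my_+$ are bounded. By (\ref{bound}) and interior parabolic estimates, every sequence $T\to\infty$ has a subsequence along which the functions $Z$ of Sec.~III converge locally uniformly. By (\ref{H}) and (\ref{main}), the limit lies in $\mathcal C_m$. In particular, $\mathcal C_1$ is not empty, by Theorem 1(c).

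It remains to identify these limits. For $Z_1,Z_2\in\mathcal C_m$, the difference $R=Z_1-Z_2$ satisfies
\begin{equation}
R_s=pR_{yy}-qw,\qquad w=e^{-2y}\big(|Z_1|^2Z_1-|Z_2|^2Z_2\big). \label{R}
\end{equation}
We have $R=O(\min(1,e^y))$ uniformly in $s$, and interior estimates give the same bound for its derivatives. Hence
\begin{equation}
P_r:=\sup_{s\in\mathbb R}N_r[R](s)\le Cr^{1/2},\qquad 2\le r<\infty. \label{P}
\end{equation}
In items 1 and 2 the constants may depend on $Z_1$ and $Z_2$, but not on $r$ or $s$.

\begin{description}\item[1. Uniqueness for $m=0$ and for $|\gamma|<\sqrt3|\sigma|$]\end{description}

With $\zeta=(Z_1+Z_2)/2$ we have the identity
\[
e^{2y}w=2|\zeta|^2R+\zeta^2\bar R+\tfrac14|R|^2R .
\]
Put $V=e^{-2y}(|Z_1|^2+|Z_2|^2)$. If $|q|<2$, the identity gives
\begin{equation}
\RE(qw\bar R)\ge c\,V|R|^2,\qquad c=1-|q|/2>0. \label{mono}
\end{equation}
If $m=0$ we choose $Z_2=0$, and then (\ref{mono}) holds with $c=1$ for every $q$.

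In both cases (\ref{diss}) holds for $v=R$, with $D$ replaced by
\[
\tilde D=c\int\phi_r\big(|R_y|^2+V|R|^2\big)dy .
\]
The estimate (\ref{wall}) also holds with $\tilde D$. For the first two terms of $\mu$ this follows from $e^{-2y}|R|^4\le2V|R|^2$. For the third, $|w|\le CV|R|$ and $V\le C(1+y)^2e^{-2y}$ on $y>0$, so the Cauchy-Schwarz inequality gives $\int_0^\infty y|w|\,dy\le C\tilde D^{1/2}$.

Consequently (\ref{avg}) holds for $R$. Since $P_r/r$ is bounded, the mean of $\mu$ over any interval of length $r^2$ is at most $C(P_r/r)^{9/10}$.

Now let $s_0\to-\infty$ in (\ref{lin}). The term $H$ disappears, since $|H|\le Cy(s-s_0)^{-1/2}$ by (\ref{K2}). We average over an interval of length $r^2$, and use the first inequality in (\ref{avg}) and $\int_0^\infty\rho_r\,ds=6r^{1/2}$. The result is
\begin{equation}
P_r\le Cr^{1/2}(P_r/r)^{9/10},\qquad\text{and hence}\qquad P_r\le Cr^{-4}.
\end{equation}
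But $P_r$ is nondecreasing in $r$, so $R=0$.

Thus $\mathcal C_0=\{0\}$ for all $p$ and $q$. Together with (\ref{upper}), this shows that for $m=0$ the function $W(y-\frac32\ln s,s)$ tends to zero uniformly on each half-line $y\ge-L$. This proves Theorem 1(b).

For $|q|<2$, the set $\mathcal C_1$ has exactly one element. Shifts in $s$ preserve $\mathcal C_1$, so this element is stationary. We write it as $e^yF(y)$.

\begin{description}\item[2. Uniqueness for $\beta\gamma=\alpha\sigma$]\end{description}

When $p=q$, the stationary equation is the same as for $p=q=1$. Item 1 therefore provides a stationary element $Z_2=e^yF$ of $\mathcal C_1$. Let $Z_1$ be any element of $\mathcal C_1$, and define
\begin{equation}
B=e^{-2y}\Big[\tfrac14|Z_1|^4-\tfrac14|Z_2|^4-|Z_2|^2\RE(\bar Z_2R)\Big],\qquad
E_r=\int\phi_r\big(|R_y|^2+2B\big)dy . \label{B}
\end{equation}
Convexity of $|Z|^4$ gives $0\le B\le\RE(\bar wR)$. Since $Z_2$ is stationary, $B_s=\RE(\bar wR_s)$.

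Put $g=w-R_{yy}$, so that $R_s=-pg$. Integration by parts gives
\begin{equation}
\frac{dE_r}{ds}=-2N_r[g]^2+2\RE\Big(p\int\phi_r'\bar R_y\,g\,dy\Big)\le-N_r[g]^2+\frac{|p|^2}{r^2}E_r . \label{E1}
\end{equation}
Integrating $\RE\int\phi_r\bar gR\,dy$ by parts in the same way gives
\begin{equation}
E_r\le2N_r[g]\,N_r[R]+r^{-2}N_r[R]^2 . \label{E2}
\end{equation}

Let $E_r^*=\sup_sE_r$, which is finite. By (\ref{E1}), the mean of $N_r[g]^2$ over $[s-r^2,s]$ is at most $CE_r^*/r^2$, and $E_r(s)$ is at most $C$ times the mean of $E_r$ over that interval. Equations (\ref{P}) and (\ref{E2}) then give
\[
E_r^*\le C(E_r^*/r)^{1/2}+C/r .
\]
So $E_r^*\le C/r$. Letting $r\to\infty$ gives $R_y=0$, and hence $R=0$.

Under either condition in (\ref{hyp}) we have shown that $\mathcal C_1=\{e^yF\}$. This gives the existence and uniqueness of $F$. It also shows that all subsequential limits coincide, so the convergence in (\ref{conv}) holds locally uniformly. The bound (\ref{upper}) extends it to $y\ge-L$.

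\begin{description}\item[3. Shape of the selected kink]\end{description}

We may assume $|q|<2$, because the profile for $p=q$ is that for $p=q=1$. Suppose that $|F(y_1)|=|F(y_2)|$ with $y_1\ne y_2$. For a suitable $\theta$, the stationary solutions $e^yF(y+y_1)$ and $e^{y+i\theta}F(y+y_2)$ of Eq.~(\ref{Y}) agree at $y=0$. Their difference satisfies $pR''=qw$, with $R,R'=O(e^y)$. Multiplying by $\bar R$ and integrating gives
\[
\int_{-\infty}^0\big[\,|R'|^2+\RE(qw\bar R)\,\big]dy=0 .
\]
By the pointwise inequality (\ref{mono}), $R=0$ for $y<0$, and then everywhere by uniqueness for ordinary differential equations. So $|F|$ is periodic, which contradicts $F\sim ye^{-y}$.

Hence $|F|$ is injective, and therefore strictly decreasing. It has a limit $F_\infty>0$ as $y\to-\infty$. Any limit of translates of $F$ in that direction is a stationary solution of the form $F_\infty e^{i\vartheta(y)}$, for which
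\[
(1+i\vartheta')^2+i\vartheta''=F_\infty^2\,q/p .
\]
The real part shows that $\vartheta'$ is a constant $k$, so $(1+ik)^2=F_\infty^2q/p$. This determines $k$ and $F_\infty$ as in (\ref{wake}) and completes the proof of Theorem 2.

\begin{description}\item[4. Global stability of the faster kinks]\end{description}

In the setting of Theorem 3, the substitution $\psi=e^{-a\xi/2}U(\xi,z)\,e^{i(\kappa z-\omega t)}$ turns Eq.~(\ref{cgl}) into
\begin{equation}
U_z=(\beta+i\alpha)\Big[U_{\xi\xi}-\nu U-\frac{|\sigma|}{\beta}e^{-a\xi}|U|^2U\Big].
\end{equation}
The kink corresponds to a stationary solution $U_K$. Let $R=U-U_K$, and define $w$ and $B$ as in (\ref{R}) and (\ref{B}), with the weight $e^{-2y}$ replaced by $|\sigma|\beta^{-1}e^{-a\xi}$. Put
\[
g=w+\nu R-R_{\xi\xi},\qquad E=\int\big(|R_\xi|^2+\nu|R|^2+2B\big)d\xi .
\]
Both $\psi$ and $\psi_K$ are bounded, so $|w|\le C|R|$ and $E$ is finite. As in item 2, $dE/dz=-2\beta\|g\|^2$ and
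\[
E\le2\RE\int\bar gR\,d\xi-\nu\|R\|^2\le\frac{\|g\|^2}{\nu}.
\]
Hence $E(z)\le E(0)e^{-2\beta\nu z}$, which proves Theorem 3.

\section{Conclusion}

We have shown that the edge of a generic localized pulse in the cubic CGLE moves with inverse velocity $u_*$ and lags by $(3/2\lambda)\ln z$, for all dispersion and Kerr coefficients. Under condition (\ref{hyp}) the edge converges to a unique kink, and the single complex number $m$ fixes its position and phase. The explicit kinks of Ref.~\cite{KT} are globally stable in a weighted norm, but they require an input with a slowly decaying tail.

Three questions remain open. We have not determined the delay for inputs with $m=0$, beyond showing that it exceeds the generic one by an unbounded amount. Outside (\ref{hyp}) we locate the front but do not claim that it has a steady profile. Finally, the convergence (\ref{conv}) does not describe the field far behind the kink, where the continuous wave may break up.

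\appendix
\section{Uniform bounds and kernel estimates}

\emph{Uniform bound.} Bounded inputs give global solutions that are smooth for $s>0$. Bounded sets of inputs have uniformly bounded orbits, and
\begin{equation}
\limsup_{s\to\infty}\|W(s)\|_{L^\infty}\le C(p,q). \label{bound}
\end{equation}
These facts are known \cite{Col,Mie}, and we recall the argument. For each $t_0$, the quantity $n=\int e^{-|t-t_0|}|\psi|^2dt$ satisfies $n_z\le Cn-|\sigma|n^2$. Its supremum $Q$ over all $t_0$ and $z\ge z_0$ is therefore bounded in terms of the input, and independently of the input when $z_0$ is large. For $0<z\le1$, Duhamel's formula gives
\[
\|\psi(z_0+z)\|_{L^\infty}\le C\min\big(\|\psi(z_0)\|_{L^\infty},\,Q^{1/2}z^{-1/4}\big)
+CQ\int_0^z\frac{\|\psi(z_0+z')\|_{L^\infty}}{(z-z')^{1/2}}\,dz' .
\]
Gronwall's inequality for weakly singular kernels completes the argument.

\emph{Smoothing.} We have $|G|=|p|^{1/2}G_0$, where $G_0$ is the real heat kernel with diffusivity $|p|^2$. Suppose that $v_s=pv_{xx}-f$, with $|f|\le\Lambda|v|$ and $e^{-x}v$ bounded. Iterating Duhamel's formula on the whole line gives
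\begin{equation}
|v(\cdot,s_0+s)|\le|p|^{1/2}e^{|p|^{1/2}\Lambda s}\,G_0(\cdot,s)*|v(\cdot,s_0)| . \label{smooth}
\end{equation}
In particular, for an input in $\mathcal X$ the function $Y$ is an $L^2$ solution of a linear parabolic equation with the bounded potential $q|W|^2$. This justifies (\ref{duh}) and (\ref{diss}).

\emph{Kernels.} For $x,x'>0$ the kernel $K$ is symmetric in $x$ and $x'$, and
\[
K(x,x',s)=-\int_{-x'}^{x'}G_x(x+h,s)\,dh .
\]
By scaling, $\|G_x\|_{L^1}=Cs^{-1/2}$, $\|G_x\|=Cs^{-3/4}$ and $|G_{xx}|\le Cs^{-3/2}$, while $\int_0^\infty|G_x|\,ds$ is finite and independent of $x\ne0$. Since $G_x$ is odd, we also get $|K|\le Cxx's^{-3/2}$. These facts give
\begin{gather}
N_r[K(\cdot,x',s)]\le Cx'\rho_r(s),\qquad N_r[\Gamma(\cdot,s)]\le C\rho_r(s), \label{K1}\\
\|K(x,\cdot,s)\|_{L^1(0,\infty)}\le Cxs^{-1/2},\qquad \|K(x,\cdot,s)\|_{L^2(0,\infty)}\le Cxs^{-3/4}, \label{K2}\\
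\int_0^\infty|K(x,x',s)|\,ds\le Cx',\qquad \int_0^\infty|\Gamma(x,s)|\,ds\le C. \label{K3}
\end{gather}
Finally, $\|G_{xx}\|=Cs^{-5/4}$ and $\|G_{xs}\|=Cs^{-7/4}$. For fixed $x'$ and $s'$ this implies
\begin{equation}
\lim_{s\to\infty}s^{3/4}\,\|K(\cdot,x',s-s')-x'\Gamma(\cdot,s)\|=0 . \label{K4}
\end{equation}

\end{document}
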